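# Asymptotic Completeness for Many-Electron Charge Transfer Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for $N$ interacting quantum particles in the field of $K$ moving centres with distinct asymptotic velocities. The potentials may be singular and long range, with decay exponent $\mu>\sqrt3-1$. This covers the impact parameter model of ion–atom collisions with any number of electrons and exact Coulomb forces. The proof rests on an almost monotone substitute for the energy, built from a function on space-time adapted to the moving collision planes.

## I. Introduction

Asymptotic completeness for time *independent* $N$-body Schrödinger operators is due to Sigal–Soffer [SS] for short range forces and to Dereziński [De] for long range forces. See also [G1, Yf, DG, HS]. All these proofs rely on conservation of energy.

In the theory of atomic collisions, the nuclei are often treated as classical particles on given paths $y_1(t),\dots,y_K(t)$, and only the electrons are quantized. This is the *charge transfer*, or *impact parameter*, model:
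$$
i\partial_t\psi=H(t)\psi,\qquad H(t)=-\sum_{i=1}^N\frac{\Delta_i}{2m_i}+\sum_{i,k}V_{ik}(x_i-y_k(t))+\sum_{i<j}V_{ij}(x_i-x_j)\tag{1.1}
$$
on $L^2(\mathbb R^{dN})$, $d\ge1$. For $K\geq2$ the energy is not conserved in any frame. One still expects that, as $t\to\infty$, each centre carries away a bound state of some of the particles, while the others form freely moving bound clusters.

For $N=1$ this was proved by Yajima [Y1], Hagedorn [Ha] and Graf [G2], and for long range potentials by Wüller [W] and Zieliński [Z1]. Non-quadratic kinetic energies are studied in [Z2, Z3], and dispersive estimates in [RSS, CM]. As far as we know, none of this work allows a Coulomb force between the light particles. Completeness has thus been open already for a proton colliding with a helium atom. Recent results on time dependent $N$-body systems concern short range potentials which are small [Y3] or periodic in time [Sk], and do not apply to (1.1).

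In this paper, we prove completeness for all $N$ and $K$. We assume, for some $\mu>\sqrt3-1$:

- **(H1)** Each potential is a sum $V^s+V^l$ of real functions. $V^s$ has compact support and $V^s(1-\Delta)^{-1}$ is compact. $V^l$ is smooth and $|\partial^\alpha V^l(x)|\le C_\alpha\langle x\rangle^{-\mu-|\alpha|}$ for all $\alpha$.
- **(H2)** $y_k\in C^3$, and $|\partial_t^jy_k(t)|\le Ct^{1-j-\mu}$ for $j=2,3$ and $t\ge1$.
- **(H3)** The velocities $v_k=\lim_{t\to\infty}\dot y_k(t)$ are distinct.

Without loss, $\mu<1$.

*Remark.* (H1) includes Coulomb potentials in $\mathbb R^3$, also with several singularities, so a centre may be a rigid molecule. (H2) includes straight lines and Rutherford hyperbolas. Nothing is assumed about eigenvalues, threshold resonances, or the size of the potentials and velocities.

Let $X=\mathbb R^{dN}$ carry the scalar product $\sum m_ix_i\cdot x_i'$, and let $p=-i\nabla$ for this metric. Let $\mathcal A$ be the set of partitions of the particles and centres into clusters, with at most one centre in each cluster. For $a\in\mathcal A$, the configurations in which each cluster sits at a single point form a moving plane
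$$
L_a(t)=y^a(t)+X_a,\qquad y^a(t)\in X^a:=X_a^\perp .
$$
We write $x=x^a+x_a$ accordingly, and put
$$
u^a=\dot y^a,\qquad v^a=\lim_{t\to\infty}u^a(t),\qquad \Lambda_a=v^a+X_a .
$$
We write $b\le a$ if $L_a(t)\subset L_b(t)$ for all $t$. Then
$$
H(t)=\tfrac12p^2+V(t),\qquad V(t,x)=\sum_bV_b(x^b-y^b(t)),\tag{1.2}
$$
where $V_b=0$ unless $b$ joins exactly one pair. From (H3) we obtain:

- **(G)** There is an index $0$ with $X_0=X$ and $V_0=0$. The $\Lambda_a$ are distinct. For any $a,b$, either there is an index $a\vee b$ with $L_{a\vee b}(t)=L_a(t)\cap L_b(t)$ for all $t$, or $\Lambda_a\cap\Lambda_b=\emptyset$.

The proofs use only (G), (H1) for the $V_b$ and (H2) for the $y^a$. Many-body forces are therefore allowed.

The internal Hamiltonian of the decomposition $a$ is the time independent operator
$$
H^a=\tfrac12(p^a)^2+\sum_{b\le a}V_b(x^b)\quad\text{on }L^2(X^a).
$$
Let $\mathcal H_{\rm pp}(H^a)$ be the closed span of its eigenvectors. From the time independent theory we need one fact (see [De] and [DG, sect. 6.6]).

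**Zero Velocity Theorem.** *Assume (H1). If $\|1(|x^a|>\epsilon t)e^{-itH^a}\varphi\|\to0$ as $t\to\infty$ for every $\epsilon>0$, then $\varphi\in\mathcal H_{\rm pp}(H^a)$.*

For $t_0$ large, (1.2) generates a unitary propagator $U(t,s)$, $t,s\ge t_0$ (Lemma 3.1). We write $U(t)=U(t,t_0)$. Define the Galilei transformation and the intercluster potential by
$$
(\mathcal G_a(t)f)(x)=e^{iu^a\cdot(x^a-y^a)+\frac i2\int_{t_0}^t|u^a|^2}f(x-y^a(t)),\qquad I_a(t,x)=\sum_{b\not\le a}V_b^l(x^b-y^b(t)).
$$
The channel space is $\mathcal H_a=\mathcal H_{\rm pp}(H^a)\otimes L^2(X_a)$. The channel dynamics, with Dollard's correction [Do], is
$$
U_a(t)=\mathcal G_a(t)\exp\Big(-it\big(H^a+\tfrac12p_a^2\big)-i\int_{t_0}^tI_a\big(\tau,y^a(\tau)+\tau p_a\big)\,d\tau\Big).\tag{1.3}
$$

Our main result is

**Theorem 1.1.** *Assume (H1–3). For every $a\in\mathcal A$, the wave operator*
$$
\Omega_a=\operatorname*{s-lim}_{t\to\infty}U(t)^*U_a(t)\big|_{\mathcal H_a}
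$$
*exists. The ranges are mutually orthogonal, and*
$$
\bigoplus_{a\in\mathcal A}\operatorname{Ran}\Omega_a=L^2(X).
$$

Along the way, we show that the centres cannot accelerate the particles indefinitely.

**Theorem 1.2.** *Assume (H1–3). Then*
$$
\sup_{t\ge t_0}\big(\|pU(t)\psi\|+t^{-1}\|xU(t)\psi\|\big)\le C\big(\|\psi\|+\|p\psi\|+\|x\psi\|\big).
$$

For Coulomb potentials and continuous paths, a unitary propagator exists on the whole time axis [Y2]. By the uniqueness in Lemma 3.1, it agrees with ours for large times. Theorem 1.1 and time reversal then give

**Corollary 1.3.** *Let $d=3$, $V_{ik}=-Z_k/|x|$ and $V_{ij}=1/|x|$. Let the paths $y_k$ be continuous on $\mathbb R$ and satisfy (H2–3) at both $+\infty$ and $-\infty$. Then the outgoing and incoming wave operators $\Omega^\pm:\bigoplus_a\mathcal H_a\to L^2(\mathbb R^{3N})$ are unitary, and so is the scattering operator $(\Omega^+)^*\Omega^-$.*

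The probabilities of all excitation, capture and ionization processes therefore add up to one. Permutations of identical particles commute with $U$ and permute the channels, so the result restricts to any symmetry type.

*Remark.* For a single centre at rest, Theorem 1.1 is Dereziński's theorem, with the same condition on $\mu$.

We now outline the proof. As in Howland's method [Ho], time is treated as a coordinate, so that the moving planes become fixed objects in $\mathbb R\times X$. There are three ingredients:

(i) an almost monotone observable that replaces the energy;

(ii) a way to compare two dynamics without energy cutoffs;

(iii) control of clusters whose size grows sublinearly.

In sect. II, we adapt Graf's construction [G1] to moving planes, smoothing it in the manner of Yafaev [Yf]. In sect. III, we prove (i). The observable is a many-body version of the one Graf used for one particle [G2]. In sect. IV, we prove (ii), which yields operators of Deift–Simon type [DS] and Theorem 1.2. In sect. V, we prove (iii). The strategy and the exponents there are Dereziński's [De]. In sect. VI, we assemble the proof of Theorem 1.1.

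## II. Functions adapted to the moving planes

Let $|a|=\dim X^a$. If $b<a$, then $X^b\subset X^a$, $|b|<|a|$ and $(y^a)^b=y^b$. By (H2),
$$
u^a-v^a=O(t^{-\mu}),\qquad y^a-tu^a=O(t^{1-\mu}).\tag{2.1}
$$
Choose $C_0$ such that $|x^{a\vee b}|^2\le C_0(|x^a|^2+|x^b|^2)$ whenever $a\vee b$ exists, and fix $\Gamma>3C_0+2$. Let $\nu_a$ be independent random variables with smooth densities supported in $[\Gamma^{|a|},2\Gamma^{|a|}]$. Define
$$
M(z)=\mathbb E\max_a(z_a+\nu_a),\qquad z\in\mathbb R^{\mathcal A}.
$$
This function is smooth and convex, and its derivatives of order $\geq1$ are bounded. Adding a constant to all $z_a$ adds the same constant to $M$. The derivatives $M_a=\partial M/\partial z_a$ are nonnegative and sum to $1$.

Call $a$ *active* at $z$ if $z_a+2\Gamma^{|a|}\ge z_c+\Gamma^{|c|}$ for all $c$. If $a$ is not active, then $M$ is independent of $z_a$ near $z$. We shall take
$$
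z_a=-d_a^2/\ell^2,\qquad d_a=|x^a-q^a|,
$$
where $(q^a,\ell)$ is either $(tu^a(t),\sqrt t)$ with $t\ge t_0$, or $(v^a,\eta)$ with $\eta>0$ small. If all joins $a\vee b$ exist, any $\ell>0$ is allowed.

**Lemma 2.1.** *If $a$ is active, then $d_a\le C\ell$, and $d_b>\ell$ for all $b\not\le a$. Moreover $\nabla^b[M_a(z(x))]=0$ on $\{d_b\le\ell\}$, for all $a,b$.*

*Proof.* Comparing $a$ with $c=0$ gives $d_a^2\le2\Gamma^{|a|}\ell^2$. Suppose that $d_b\le\ell$ and $b\not\le a$. If $a\vee b$ does not exist, the distance between $q^a+X_a$ and $q^b+X_b$ is much larger than $\ell$, by (G) and (2.1). This is impossible. Otherwise $c=a\vee b$ satisfies $|c|>|a|$ and $d_c^2\le3C_0\Gamma^{|a|}\ell^2$. Hence
$$
z_c+\Gamma^{|c|}\ge(\Gamma-3C_0)\Gamma^{|a|}>z_a+2\Gamma^{|a|},
$$
a contradiction.

On $\{d_b\le\ell\}$, therefore, every active $c$ satisfies $c\ge b$. For such $c$, $d_c^2-d_b^2$ is independent of $x^b$. Since $M_a$ is invariant under a common shift of its arguments, the last claim follows. $\square$

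Only active indices enter the derivatives of $M$. So each $x$-derivative of $M(z(x))$ or $M_a(z(x))$ contributes a factor $O(\ell^{-1})$.

With the first choice of $(q^a,\ell)$, define
$$
S=\tfrac12M(z),\qquad R=\frac{|x|^2}{2t}+S,\qquad w_a=M_a(z).
$$
For a function of $(t,x)$, a dot denotes $\partial_t+t^{-1}x\cdot\nabla$.

**Lemma 2.2.** *For $t_0$ large and $t\geq t_0$:*

(a) *$\partial_x^\alpha S=O(t^{-|\alpha|/2})$ and $\dot S=O(t^{-1})$.*

(b) *$\nabla^bR=u^b$ for $|x^b-y^b|\le\frac12\sqrt t$, and $(\partial_t+\nabla R\cdot\nabla)V=O(t^{-1-\mu/2})$.*

(c) *For $s\in\mathbb R$ and $\zeta\in X$, the space-time Hessian of $R$ satisfies*
$$
\nabla^2_{t,x}R\,\big[(s,\,sx/t+\zeta)\big]\ge\frac1t\sum_aw_a|\zeta_a|^2-Ct^{-1-\mu}(s^2+|\zeta|^2).
$$

*Proof.* The first bound in (a) was just noted. The second follows from
$$
\dot z_a=-d_a^2/t^2+2(x^a-tu^a)\cdot\dot u^a,
$$
since $d_a\le C\sqrt t$ for active $a$, and $\mu>1/2$.

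Next, $R=\frac12M((2R_a)_a)$, where
$$
R_a=\frac{|x_a|^2}{2t}+u^a\cdot x^a-\frac t2|u^a|^2 .
$$
Hence $\nabla R=\sum w_a(x_a/t+u^a)$. If $|x^b-y^b|\le\frac12\sqrt t$, then $d_b\le\sqrt t$ by (2.1). All active $a$ then satisfy $a\ge b$, and so $\nabla^bR=u^b$. For $t_0$ large, this region contains a neighbourhood of the support of $V_b^s$. Outside it, $|\nabla^bR-u^b|\le C|x^b-y^b|/t$. As
$$
(\partial_t+\nabla R\cdot\nabla)V_b=(\nabla^bR-u^b)\cdot(\nabla V_b)(x^b-y^b),
$$
(b) follows from (H1).

Convexity of $M$ gives $\nabla^2_{t,x}R\ge\sum w_a\nabla^2_{t,x}R_a$. On the vector in (c), the Hessian of $R_a$ equals
$$
\frac{|\zeta_a|^2}t+2s\,\dot u^a\cdot\zeta^a+s^2\Big[\Big(\frac{2\dot u^a}t+\ddot u^a\Big)\cdot(x^a-tu^a)-t|\dot u^a|^2\Big].
$$
Now use (H2) and $d_a\le C\sqrt t$. $\square$

The second choice of $(q^a,\ell)$ gives functions of the velocity $\xi\in X$. Call a real smooth function $J$ *flat* if, for some $\epsilon_0>0$ and all $b$,
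$$
\nabla^bJ(\xi)=0\quad\text{whenever }|\xi^b-v^b|\le\epsilon_0 .
$$
Let $j_a(\xi)=M_a(z(\xi))$, and put
$$
\Pi_\eta(\xi)=\sum_aj_a(\xi)(\xi_a+v^a),\qquad J_*(\xi)=\tfrac12\sum_aj_a(\xi)|\xi_a+v^a|^2,
$$
with one fixed $\eta$ in the definition of $J_*$. Let $C_b^\infty$ denote the functions that are bounded together with all their derivatives. Lemma 2.1 immediately gives

**Lemma 2.3.** *$|\Pi_\eta(\xi)-\xi|\le C\eta$. For real $F\in C_b^\infty$, the function $F\circ\Pi_\eta$ is flat and belongs to $C_b^\infty$. The function $J_*$ is flat, and $J_*-\frac12|\xi|^2\in C_b^\infty$.*

## III. Energy estimate

The comparison dynamics used later require a slightly larger class than (1.2). We call
$$
H(t)=\tfrac12p^2+V(t)+W(t)
$$
*admissible* if $V$ is as in (1.2), and $W$ is real, jointly continuous together with its $x$-derivatives, and
$$
|\partial_x^\alpha W(t,x)|\le C_\alpha t^{-\mu-|\alpha|}\qquad(|\alpha|\ge1).\tag{3.1}
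$$
Let $D=\partial_t+i[H(t),\cdot\,]$, and let $\operatorname{Re}A=\frac12(A+A^*)$. For a real function $f(t,x)$,
$$
Df=\partial_tf+\operatorname{Re}(\nabla f\cdot p),\qquad D^2f=\operatorname{Hess}f-\tfrac14\Delta^2f-\nabla f\cdot\nabla(V+W).\tag{3.2}
$$
Here $\operatorname{Hess}f$ is the quadratic form obtained by evaluating $\nabla^2_{t,x}f$ on the vector $(\psi,p\psi)$ and integrating in $x$.

Put
$$
\hat p=p-x/t,\qquad \|\psi\|_t^2=\|\psi\|^2+\|\hat p\psi\|^2,\qquad \mathcal Q_t^k=e^{i|x|^2/2t}H^k(X),
$$
so that $\|\cdot\|_t$ is the norm of $\mathcal Q^1_t$. Our substitute for the energy is
$$
E(t)=\tfrac12p^2+V-DR=\tfrac12\hat p^2+V-\operatorname{Re}(\nabla S\cdot\hat p)-\dot S.\tag{3.3}
$$

**Lemma 3.1.** *An admissible $H(t)$ generates a unitary propagator $U(t,s)$, $t,s\ge t_0$, which maps $\mathcal Q_s^k$ onto $\mathcal Q_t^k$ for $k=1,2$. Its orbits are the only distribution solutions that are continuous in $L^2$.*

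*Proof.* We freeze the singularities by a change of variables, as in [KY]. Let $T_1(t)$ be the unitary propagator of the first order operator $\operatorname{Re}(\nabla R\cdot p)+\dot S+W$. It is transport along the flow of $\nabla R$, multiplied by a phase. Locally in $t$, the flow and the phase have bounded derivatives of all orders $\ge1$, so $T_1$ preserves $H^k$.

Put $T=e^{i|x|^2/2t}T_1$. Then $i\partial_tT=(H-E)T$, and the substitution $\psi=Tf$ turns the equation into $i\partial_tf=T^*ETf$. By Lemma 2.2(b), the flow leaves each $V_b^s(x^b-y^b(t))$ unchanged. So $T^*ET$ is the sum of a uniformly elliptic operator with $C_b^\infty$ coefficients and a time independent potential of relative bound $0$. It is self-adjoint on $H^2$ and strongly $C^1$ in $t$.

By Kato's theorem [RS, Theorem X.70], such a family generates a unitary propagator preserving $H^2$. It preserves $H^1$ by interpolation. Uniqueness follows by duality. $\square$

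In the frame of this proof, $H^2$ solutions are $C^1$ in $L^2$. This justifies the Heisenberg formula for $E$. It also justifies the formula for first order operators in $\hat p$ with $C_b^\infty$ coefficients which contain no $X^b$-derivatives near the support of $V_b^s$. The integrated formulas extend to $\mathcal Q^1$ solutions by density.

Define
$$
G(t,\psi)=\frac1t\sum_a\int w_a(t,x)\,|\hat p_a\psi|^2\,dx .
$$

**Proposition 3.2 (Energy estimate).** *Let $H$ be admissible, $T\ge t_0$, and let $\psi(t)$ be a solution with $\psi(T)\in\mathcal Q^1_T$. Then*
$$
\sup_{t\ge T}\|\psi(t)\|_t^2+\int_T^\infty G(t,\psi(t))\,dt\le C\|\psi(T)\|_T^2,\tag{3.4}
$$
*with $C$ independent of $T$.*

*Proof.* The potential $V$ is infinitesimally form bounded by $p^2$, uniformly in $t$. By gauge invariance the same holds with $\hat p^2$. By (3.3) and Lemma 2.2(a), there is thus a constant $C_1$ such that $\langle\psi,(E+C_1)\psi\rangle$ is comparable to $\|\psi\|_t^2$, uniformly in $t$. From (3.2),
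$$
DE=(\partial_t+\nabla R\cdot\nabla)V-\operatorname{Hess}R+\tfrac14\Delta^2S-\operatorname{Re}\big(\nabla W\cdot(\hat p-\nabla S)\big).
$$
The inequality of Lemma 2.2(c) extends to complex vectors, and we apply it with $(s,\zeta)=(\psi,\hat p\psi)$. Together with Lemma 2.2(a,b) and (3.1), this gives
$$
\frac d{dt}\langle E+C_1\rangle+G\le Ct^{-1-\mu/2}\langle E+C_1\rangle .
$$
Gronwall's inequality yields (3.4). $\square$

## IV. Comparison of dynamics and proof of Theorem 1.2

Let $J\in C_b^\infty$ be flat. Write $J_t=J(x/t)$, and evaluate the derivatives of $J$ at $x/t$. Put
$$
A_J=D(tJ_t)=J_t+\operatorname{Re}(\nabla J\cdot\hat p).
$$
By (3.2),
$$
DA_J=t^{-1}\hat p\cdot\nabla^2J\,\hat p-\tfrac14t^{-3}\Delta^2J-\nabla J\cdot\nabla(V+W).\tag{4.1}
$$
Let $t$ be large, depending on $\epsilon_0$. On the support of $w_a$ we have $|x^a/t-v^a|<\epsilon_0$, so $\nabla J$ and $\nabla^2J$ involve only directions in $X_a$ there. Also $\nabla^bJ=0$ for $|x^b-y^b|\le\epsilon_0t/2$. Inserting $\sum w_a=1$, we get
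$$
|\langle\varphi,(DA_J)\psi\rangle|\le CG(t,\varphi)^{1/2}G(t,\psi)^{1/2}+Ct^{-1-\mu}\|\varphi\|\|\psi\|,\tag{4.2}
$$
$$
\|(A_J-J_t)\psi\|\le C\big(tG(t,\psi)\big)^{1/2}+Ct^{-1}\|\psi\|.\tag{4.3}
$$

**Proposition 4.1.** *Let $H_1,H_2$ be admissible for the same planes, and let $J\in C_b^\infty$ be flat. Assume either that $H_1=H_2$, or that $J$ has compact support and the two total potentials coincide for large $t$ and $x/t$ near $\operatorname{supp}J$. Then $\operatorname{s-lim}U_2(t)^*J_tU_1(t)$ exists.*

*Proof.* By density, it suffices to consider $\psi(t)=U_1(t)\psi$ with $\psi\in\mathcal Q^1_{t_0}$. Put $\Psi(t)=U_2(t)^*J_t\psi(t)$.

By (3.4), there are times $t_n\in[2^n,2^{n+1}]$ with $t_nG(t_n,\psi(t_n))\to0$. Along this sequence the right side of (4.3) tends to $0$. Applying (4.2) to $J^2$ and $H_1$, we see that $\langle\psi(t),A_{J^2}\psi(t)\rangle$ converges. Hence $\|\Psi(t_n)\|$ converges.

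For fixed $m$, let $\varphi(t)=U_2(t)\Psi(t_m)$. Then $\varphi(t_m)=J_{t_m}\psi(t_m)$ has bounded $\|\cdot\|_{t_m}$ norm. Proposition 3.2 for $H_2$, started at time $t_m$, gives
$$
\int_{t_m}^\infty G(t,\varphi(t))\,dt\le C\quad\text{uniformly in }m.
$$
Since $(H_2-H_1)A_J=0$, the derivative of $\langle\varphi(t),A_J\psi(t)\rangle$ is bounded by (4.2). Integrate from $t_m$ to $t_n$, and use the Schwarz inequality and (4.3). We obtain
$$
\sup_{n>m}\big|\langle\Psi(t_m),\Psi(t_n)\rangle-\|\Psi(t_m)\|^2\big|\to0\qquad(m\to\infty).
$$
As the norms converge, $\Psi(t_n)$ is a Cauchy sequence.

Finally, $\Psi'(t)=t^{-1}U_2(t)^*(A_J-J_t)\psi(t)$. By (4.3), the variation of $\Psi$ on $[2^n,2^{n+1}]$ is at most $C(\int_{2^n}^\infty G)^{1/2}+C2^{-n}$, which tends to $0$. $\square$

*Proof of Theorem 1.2.* We prove it for every admissible $H$. Let $F$ be smooth, concave and nondecreasing, with $F(s)=s$ for $s\le1$ and $F$ constant for $s\ge3$. Take $J=nF(J_*/n)\geq 0$. By Lemma 2.3, $J$ is flat with $\epsilon_0$ independent of $n$, and we enlarge $t_0$ to suit this $\epsilon_0$. Uniformly in $n\geq1$,
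$$
|\nabla J|^2\le C(1+J),\qquad |\nabla^bJ(\xi)|\le C(1+|\xi^b|),\qquad |\partial^\alpha J|\le C\quad(2\le|\alpha|\le4).
$$
In particular, $\nabla J\cdot\nabla V=O(t^{-1-\mu})$ still holds.

Normalize $\|\psi\|+\|p\psi\|+\|x\psi\|=1$, and let $Y(t)=\sup_{s\le t}\langle\psi(s),J_s\psi(s)\rangle$, which is finite. Integrating (4.1) and using (3.4) gives $\langle A_J\rangle\le C+CY^{1/2}$. By (3.4) again, $|\langle A_J-J_t\rangle|\le C+CY^{1/2}$. Hence $Y\le C$, uniformly in $n$. Letting $n\to\infty$ bounds $t^{-1}\|x\psi(t)\|$. The bound on $p=\hat p+x/t$ then follows from (3.4). $\square$

We say that $\psi(t)$ *concentrates on* a closed set $Q\subset X$ if
$$
\big\|1(\operatorname{dist}(x/t,Q)>\epsilon)\,\psi(t)\big\|\to0\quad\text{for every }\epsilon>0 .
$$

**Corollary 4.2.** *For admissible $H$, there is a vector $P^+$ of commuting self-adjoint operators such that*
$$
\operatorname*{s-lim}_{t\to\infty}U(t)^*F(x/t)U(t)=F(P^+)
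$$
*for all bounded continuous $F$. The orbit $U(t)\psi$ concentrates on $Q$ if and only if $\psi=1_Q(P^+)\psi$.*

*Proof.* By Proposition 4.1 and Lemma 2.3, the limit exists for $F\in C_0(X)$. It defines a $*$-representation of $C_0(X)$. By Theorem 1.2, the distribution of $x/t$ is tight for a dense set of $\psi$, hence for all $\psi$. So the representation is nondegenerate, and the convergence extends to bounded continuous $F$. For the last claim, take $F=\min(1,\operatorname{dist}(\cdot,Q))$. $\square$

## V. Slowly spreading clusters

In this section all $y^b=0$, and $\mathcal A$ has a largest element $a$. Thus $V$ is time independent and depends only on $x^a$.

**Proposition 5.1.** *Let $H=\frac12p^2+V+W$ and $H'=\frac12p^2+V+W'$ be admissible, with $W=W'$ on $X_a$. If $U(t)\psi$ concentrates on $X_a$, then $U'(t)^*U(t)\psi$ converges.*

We begin with a reduction. The gauge factor $e^{-i\int W\,dt}$ removes $W$, and Kato's theorem then shows that $U$ preserves $H^2$ and $H^1$. The Heisenberg derivatives below may be computed in this gauge. From $D(\frac12p^2+V)=-\operatorname{Re}(\nabla W\cdot p)$ and (3.1),
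$$
\|U(t,s)\|_{H^1\to H^1}\le C\qquad(t,s\ge t_0),\tag{5.1}
$$
and likewise for $U'$.

Fix $\chi\in C_0^\infty(X^a)$ with $0\le\chi\le1$, equal to $1$ for $|x^a|\le1$ and to $0$ for $|x^a|\ge2$. The projection $1_{X_a}(P^+)$ is the strong limit of $U(t)^*\chi(x^a/\eta t)U(t)$, as $t\to\infty$ and then $\eta\to0$. By (5.1) it is bounded on $H^1$. So it suffices to prove the proposition for $\psi\in H^1$.

Let
$$
\rho(x)=M\big((-|x^c|^2)_c\big),\qquad r=\big(|x^a|^2+\rho\big)^{1/2}.
$$
The function $r$ is the $L^2(d\nu)$ norm of $\max_c(|(x^a)_c|^2+\nu_c)^{1/2}$. It is therefore convex, with $|\nabla r|\le1$ and $r\geq |x^a|$. By Lemma 2.1, $\nabla^br=0$ for $|x^b|\le1$.

Active arguments of $M$ are bounded, so $(x\cdot\nabla)^k\rho\in C_b^\infty$ for all $k$. Also $\rho\ge1$. Hence $\nabla r$ belongs to $C_b^\infty$, and so do
$$
q=r-x\cdot\nabla r=\big(\rho-\tfrac12x\cdot\nabla\rho\big)/r,\qquad \nabla^2r\,x=-\nabla q,\qquad x\cdot\nabla^2r\,x=-x\cdot\nabla q .
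$$

Put $\delta=2/(2+\mu)$. The condition $\sqrt3-1<\mu<1$ says exactly that $2/3<\delta<\mu$. Choose exponents with
$$
1-\mu<\theta_0<\theta<1-\delta,\qquad 1-\theta_0<\kappa<\mu.\tag{5.2}
$$
Let $\ell=t^\delta$, $r_t=\ell\,r(x/\ell)$, and define the radial velocity
$$
\gamma=Dr_t=\operatorname{Re}(\nabla r_t\cdot p)+\dot\ell\,q(x/\ell).
$$
It is a self-adjoint first order operator. By (3.2), $D\gamma=\mathcal M+e$, where
$$
\mathcal M=\ell^{-1}\big(p-\dot\ell x/\ell\big)\cdot(\nabla^2r)(x/\ell)\,\big(p-\dot\ell x/\ell\big)\ge0,
$$
$$
e=\ddot\ell\,q(x/\ell)-\tfrac14\Delta^2r_t-\nabla r_t\cdot\nabla(V+W)=O(t^{\delta-2}).
$$
For the last bound we used that $\nabla r_t\cdot\nabla V_b$ is supported in $|x^b|\ge\ell$, and that $\delta(1+\mu)=2-\delta$.

Let $O_1(\epsilon)$ denote a form bounded by $C\epsilon\|\varphi\|_{H^1}\|\psi\|_{H^1}$. The coefficients of $\gamma$ are $O(1)$ and those of $\mathcal M$ are $O(\ell^{-1})$. Each $x$-derivative of a coefficient gains a factor $\ell^{-1}$. Therefore
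$$
[\gamma,[\gamma,\mathcal M]]=O_1(\ell^{-3}).\tag{5.3}
$$

Let $h(s)=\frac12-\frac1\pi\arctan s$. For $C^1$ functions $\lambda(t),\beta(t)$ with $1\le\lambda\le t^\theta$, put $\sigma=\lambda(\gamma-\beta)$.

**Lemma 5.2.** *For large $t$,*
$$
Dh(\sigma)=-\lambda\mathcal N+\big(\dot\lambda\sigma/\lambda-\lambda\dot\beta\big)h'(\sigma)+O_1\big(\lambda t^{\delta-2}+\lambda^3t^{-3\delta}\big),\tag{5.4}
$$
*where $\mathcal N=\frac1{2\pi}\sum_\pm(\sigma\pm i)^{-1}\mathcal M(\sigma\mp i)^{-1}\ge0$.*

*Proof.* The commutator $[\partial^\alpha,\sigma]$ has order $|\alpha|$ and coefficients $O(\lambda/\ell)$. So $e^{i\tau\sigma}$ has norm at most $Ce^{C\lambda|\tau|/\ell}$ on $H^k$, $|k|\le4$. Since $\lambda/\ell\to0$, the resolvent $\mathcal R_s=(\sigma-is)^{-1}$ has norm at most $C/s$ on these spaces for $s\ge1$.

We use
$$
\arctan\sigma=\int_1^\infty\operatorname{Re}\mathcal R_s\,ds,\qquad D\mathcal R_s=-\mathcal R_s(D\sigma)\mathcal R_s,\tag{5.5}
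$$
with $D\sigma=\lambda\mathcal M+\lambda e+\dot\lambda\sigma/\lambda-\lambda\dot\beta$. The last two terms commute with $\sigma$ and give the second term of (5.4). The term $\lambda e$ contributes $O(\lambda t^{\delta-2})$.

For the first term, write
$$
\mathcal R_s\mathcal M\mathcal R_s=\tfrac12\{\mathcal R_s^2,\mathcal M\}-\tfrac12\mathcal R_s^2[\sigma,[\sigma,\mathcal M]]\mathcal R_s^2 ,
$$
and note that $-\int_1^\infty\operatorname{Re}\mathcal R_s^2\,ds=(1+\sigma^2)^{-1}=\mathcal R_1^*\mathcal R_1$. Moreover,
$$
\{\mathcal R_1^*\mathcal R_1,\mathcal M\}=\mathcal R_1^*\mathcal M\mathcal R_1+\mathcal R_1\mathcal M\mathcal R_1^*+\mathcal R_1^*\mathcal R_1[\sigma,[\sigma,\mathcal M]]\mathcal R_1\mathcal R_1^* .
$$
The double commutators are $O_1(\lambda^2\ell^{-3})$ by (5.3). $\square$

From now on $\lambda=t^\theta$ and $\beta=t^{-\theta_0}$, and $\epsilon>0$ denotes a small exponent. Then $\dot\lambda\sigma/\lambda-\lambda\dot\beta=(\theta\sigma+\theta_0\lambda\beta)/t$. The negative part of $(\theta\sigma+\theta_0\lambda\beta)/(1+\sigma^2)$ is $O(1/\lambda\beta)=O(t^{\theta_0-\theta})$. Since $\theta+\delta-2<-1$ and $3\theta-3\delta<3-6\delta<-1$, Lemma 5.2 gives
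$$
Dh(\sigma)=-\mathcal P+O_1(t^{-1-\epsilon}),\qquad \mathcal P=\lambda\mathcal N+\frac{(\theta\sigma+\theta_0\lambda\beta)_+}{\pi t(1+\sigma^2)}\ge0.\tag{5.6}
$$

Choose smooth monotone functions $F_\pm\ge0$ with $F_+^2+F_-^2=1$, such that $F_+=0$ on $(-\infty,1]$, $F_+=1$ on $[2,\infty)$, and $(F_+^2)'=k^2$ with $k\in C_0^\infty$. Put $k_1(s)=\sqrt s\,k(s)$. We evaluate all these functions at $r_t/L$, where $L=nt^\kappa$ and $n\ge1$. Define
$$
\Theta_\pm=F_\pm h(\sigma)F_\pm .
$$

**Lemma 5.3.** *There is a form $\mathcal P_1\ge0$, the same for $H$ and $H'$, such that, uniformly in $n$,*
$$
D\Theta_\pm=-F_\pm\mathcal PF_\pm\mp\mathcal P_1+O_1(t^{-1-\epsilon}).\tag{5.7}
$$

*Proof.* For a function $g\in C_b^\infty$ of $r_t/L$, we have $[\gamma,g]=O(1/L)$ in operator norm. By (5.5), also
$$
[h(\sigma),g]=O(\lambda/L).\tag{5.8}
$$
Furthermore,
$$
DF_\pm=\frac1{2L}\{F_\pm',\gamma\}-\frac\kappa t\,\frac{r_t}LF_\pm' .
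$$
We commute the functions of $r_t/L$, using that $\gamma:H^1\to L^2$ is bounded and that $2F_\pm F_\pm'=\pm k^2$. This gives
$$
(DF_\pm)hF_\pm+F_\pm h\,(DF_\pm)=\pm\Big(\frac1Lk\,\gamma h(\sigma)\,k-\frac\kappa tk_1h(\sigma)k_1\Big)+O_1\Big(\frac\lambda{L^2}+\frac\lambda{tL}\Big).
$$
Since $sh(s)\le1$ for all real $s$, we have $\gamma h(\sigma)\le\beta+1/\lambda\le2\beta$. Therefore
$$
\mathcal P_1=\frac1Lk\big(2\beta-\gamma h(\sigma)\big)k+\frac\kappa tk_1h(\sigma)k_1\ge0 .
$$
By (5.2), the quantities $\beta/L$, $\lambda/L^2$ and $\lambda/(tL)$ are all $O(t^{-1-\epsilon})$. Adding $F_\pm(Dh)F_\pm$ from (5.6) proves (5.7). $\square$

Integrate (5.7), first with the upper sign and then with the lower sign. By (5.1), every $H^1$ solution $\varphi(t)$ for $H$ or $H'$ satisfies, for large $T$,
$$
\int_T^\infty\big\langle\varphi(t),(\mathcal P_1+F_-\mathcal PF_-)\varphi(t)\big\rangle\,dt\le C\|\varphi(T)\|_{H^1}^2 .\tag{5.9}
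$$

**Lemma 5.4.** *Let $\psi\in H^1$, and suppose that $\psi(t)=U(t)\psi$ concentrates on $X_a$. Then, with $n=1$, $(1-\Theta_-)\psi(t)\to0$.*

*Proof.* We first show that
$$
\liminf_{t\to\infty}\|\min(1,|\gamma|)\,\psi(t)\|=0.\tag{5.10}
$$
Given $\eta>0$, take a $\mathcal Q^1$ solution $\psi'(t)$ with $\|\psi'-\psi\|\le\eta$. With $\chi=\chi(x^a/\eta t)$,
$$
\|\min(1,|\gamma|)\psi(t)\|\le\|(1-\chi)\psi(t)\|+\eta+\|\gamma\chi\psi'(t)\| .
$$
The first term tends to $0$. We have $\gamma=\nabla r_t\cdot\hat p+\nabla r_t\cdot x^a/t+o(1)$. On the support of $w_c$, $|x^c|\le C\sqrt t<\ell$ for large $t$, so $\nabla r_t\in X_c$ there. Hence
$$
\|\gamma\chi\psi'(t)\|\le\big(tG(t,\psi'(t))\big)^{1/2}+2\eta\|\psi'\|+o(1).
$$
By Proposition 3.2, $\liminf tG=0$. Letting $\eta\to0$ proves (5.10).

Next, apply Lemma 5.2 on $[T,\infty)$ with the *constant* parameters $\lambda=T^\theta$ and $\beta=T^{-\theta_0}$. For $t\geq T$ it gives
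$$
\big\langle h\big(T^\theta(\gamma(t)-T^{-\theta_0})\big)\big\rangle_{\psi(t)}\le\langle h(\sigma(T))\rangle_{\psi(T)}+CT^{-\epsilon}.
$$
By (5.10), the left side tends to $h(-T^{\theta-\theta_0})\|\psi\|^2$ along a sequence $t\to\infty$. Now let $T\to\infty$. Since $0\le h\le1$ and $h(-\infty)=1$, we obtain
$$
(1-h(\sigma))\psi(t)\to0.\tag{5.11}
$$

Finally, pick $\kappa'\in(1-\theta_0,\kappa)$, and use (5.7) for $\Theta_+$ with $L=nt^{\kappa'}$. Together with (5.8) and (5.11), it gives
$$
\limsup_{t\to\infty}\|F_+(r_t/nt^{\kappa'})\psi(t)\|^2\le\|F_+(r_T/nT^{\kappa'})\psi(T)\|^2+CT^{-\epsilon}.
$$
As $F_+$ is nondecreasing, the left side dominates $\limsup\|F_+(r_t/t^\kappa)\psi(t)\|^2$. Letting $n\to\infty$ and then $T\to\infty$ shows that $F_+(r_t/t^\kappa)\psi(t)\to0$. Since $1-F_-\le F_+$, this and (5.11) prove the lemma. $\square$

*Proof of Proposition 5.1.* Let $\psi\in H^1$ and $n=1$. For large $T$, put $\varphi(t)=U'(t,T)\psi(T)$. By (5.1), $\varphi(t)$ is bounded in $H^1$, uniformly in $t$ and $T$. We have
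$$
\frac d{dt}\langle\varphi,\Theta_-\psi\rangle=\langle\varphi,(D\Theta_-)\psi\rangle+i\langle\varphi,(W'-W)\Theta_-\psi\rangle .
$$
On the support of $F_-$, $|x^a|\le2t^\kappa$. There $|W'-W|\le Ct^{\kappa-1-\mu}$, which is integrable because $\kappa<\mu$.

For the first term, we use (5.7), the Schwarz inequality for the positive forms, and (5.9). The integral in (5.9) is bounded for $\varphi$, and it tends to $0$ for $\psi$ as $T\to\infty$. With Lemma 5.4, we conclude that
$$
\sup_{t\ge T}\big|\langle\varphi(t),\psi(t)\rangle-\|\psi\|^2\big|\to0\qquad(T\to\infty).
$$
This is the Cauchy criterion for the vectors $U'(t)^*\psi(t)$, which have constant norm. $\square$

## VI. Channel dynamics and proof of Theorem 1.1

We return to (1.2). Let
$$
Z_a=\Lambda_a\setminus\bigcup_{b\not\le a}\Lambda_b .
$$
By (G), for each $\xi$ the set $\{b:\xi\in\Lambda_b\}$ has a largest element. So the $Z_a$ form a partition of $X$. Each $Z_a$ is relatively open and has full measure in $\Lambda_a$.

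Fix $a$ and a compact set $Q\subset Z_a$. By Lemma 2.3, there are a flat $J\in C_0^\infty(X)$ and a real $\chi\in C_0^\infty(X)$ such that $J=1$ near $Q$, $\chi=1$ near $\operatorname{supp}J$, and $\operatorname{supp}\chi$ meets no $\Lambda_b$ with $b\not\le a$. Put
$$
W(t,x)=\chi(x/t)I_a(t,x),\qquad W_0(t,x_a)=W(t,y^a(t)+x_a).
$$
Both satisfy (3.1). Let $Y(t)$ be the propagator of $\frac12p_a^2+W_0(t,x_a)$ on $L^2(X_a)$, and let
$$
Y_D(t)=\exp\Big(-\tfrac i2tp_a^2-i\int_{t_0}^tW_0(\tau,\tau p_a)\,d\tau\Big).
$$

**Lemma 6.1.** *$Y(t)^*Y_D(t)$ and $Y_D(t)^*Y(t)$ converge strongly. Moreover $Y_D(t)^*F(x_a/t)Y_D(t)\to F(p_a)$ strongly, for bounded continuous $F$.*

*Proof.* This is standard, and we recall the argument. For either dynamics, the Heisenberg derivative of $x_a-tp_a$ is $t\nabla W_0=O(t^{-\mu})$. So $\|(x_a-tp_a)f(t)\|=O(t^{1-\mu})$ along orbits with Schwartz data. This implies the last claim.

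The components of $\zeta_s=sx_a+(1-s)tp_a$ commute with each other, and
$$
W_0(t,x_a)-W_0(t,tp_a)=\int_0^1\Big(\nabla W_0(t,\zeta_s)\cdot(x_a-tp_a)+\tfrac{it}2\Delta W_0(t,\zeta_s)\Big)ds .
$$
On such orbits this is $O(t^{-2\mu})$, which is integrable. Cook's method applies in both directions. $\square$

*Proof of Theorem 1.1.* Consider four families of orbits:

1. the solutions for $H(t)$;
2. the solutions for $\frac12p^2+\sum_{b\le a}V_b(x^b-y^b(t))+W(t,x)$;
3. the functions $\mathcal G_a(t)\big(e^{-itH^a}\otimes Y(t)\big)\varphi$, $\varphi\in L^2(X)$;
4. the functions $\mathcal G_a(t)\big(e^{-itH^a}\otimes Y_D(t)\big)\varphi$, $\varphi\in L^2(X)$.

Let $\mathcal S_j$ be the set of orbits in family $j$ that concentrate on $Q$, taken modulo functions tending to $0$ in norm. We claim that the four sets are equal.

For large $t$, the potentials of the first two families coincide when $x/t$ is near $\operatorname{supp}J$. An orbit concentrating on $Q$ satisfies $(1-J_t)\psi(t)\to0$. Proposition 4.1, applied in both directions, gives $\mathcal S_1=\mathcal S_2$.

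Next, apply $\mathcal G_a(t)^{-1}$. The second family becomes the set of solutions for
$$
H^a+\tfrac12p_a^2+W(t,x+y^a(t))+\dot u^a(t)\cdot x^a ,
$$
and the third becomes the set of solutions for $H^a+\frac12p_a^2+W_0(t,x_a)$. By (H2), both Hamiltonians are admissible for the static planes $X_b$, $b\le a$. Their potentials agree on $X_a$. Since $y^a/t\to v^a$, concentration on $Q$ becomes concentration on $Q-v^a\subset X_a$. Proposition 5.1, applied in both directions, gives $\mathcal S_2=\mathcal S_3$. Lemma 6.1 gives $\mathcal S_3=\mathcal S_4$.

We now identify $\mathcal S_4$. If an orbit of the fourth family concentrates on $Q$, then
$$
\|1(|x^a|>\epsilon t)e^{-itH^a}\varphi\|\to0\quad\text{for all }\epsilon>0 .
$$
Expanding $\varphi$ in an orthonormal basis of $L^2(X_a)$ and applying the Zero Velocity Theorem to each coefficient, we get $\varphi\in\mathcal H_a$. Conversely, for $\varphi\in\mathcal H_a$ the orbit $e^{-itH^a}\varphi$ is precompact, so the same limit holds. By the last part of Lemma 6.1, the orbit therefore concentrates on $Q$ if and only if
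$$
\varphi\in\mathcal H_{a,Q}:=1_Q(v^a+p_a)\,\mathcal H_a .
$$
On this subspace, $W_0(\tau,\tau p_a)=I_a(\tau,y^a(\tau)+\tau p_a)$ for all large $\tau$. So for large $t$ the fourth evolution differs from (1.3) only by a fixed unitary function of $p_a$. We have shown that
$$
\mathcal S_1=\{U_a(t)\varphi:\ \varphi\in\mathcal H_{a,Q}\}.
$$
By Corollary 4.2, this says that $\Omega_a$ exists on $\mathcal H_{a,Q}$ and maps it isometrically onto $\operatorname{Ran}1_Q(P^+)$.

Let $Q$ increase to $Z_a$. The spaces $\mathcal H_{a,Q}$ have dense union in $\mathcal H_a$. Hence $\Omega_a$ exists on $\mathcal H_a$, and
$$
\operatorname{Ran}\Omega_a=\operatorname{Ran}1_{Z_a}(P^+).
$$
Since the $Z_a$ partition $X$, these ranges are mutually orthogonal and span $L^2(X)$. $\square$

## References

[CM] G. Chen, A. Moutinho, *Scattering theory and dispersive estimates for general 1d charge transfer models*, arXiv:2510.11807.

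[De] J. Dereziński, *Asymptotic completeness of long-range $N$-body quantum systems*, Ann. of Math. 138 (1993), 427–476.

[DG] J. Dereziński, C. Gérard, *Scattering Theory of Classical and Quantum $N$-Particle Systems*, Springer, 1997.

[Do] J. Dollard, *Asymptotic convergence and the Coulomb interaction*, J. Math. Phys. 5 (1964), 729–738.

[DS] P. Deift, B. Simon, *A time-dependent approach to the completeness of multiparticle quantum systems*, Comm. Pure Appl. Math. 30 (1977), 573–583.

[G1] G. M. Graf, *Asymptotic completeness for $N$-body short-range quantum systems: a new proof*, Comm. Math. Phys. 132 (1990), 73–101.

[G2] G. M. Graf, *Phase space analysis of the charge transfer model*, Helv. Phys. Acta 63 (1990), 107–138.

[Ha] G. Hagedorn, *Asymptotic completeness for the impact parameter approximation to three particle scattering*, Ann. Inst. H. Poincaré A 36 (1982), 19–40.

[Ho] J. Howland, *Stationary scattering theory for time-dependent Hamiltonians*, Math. Ann. 207 (1974), 315–335.

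[HS] W. Hunziker, I. M. Sigal, *Time-dependent scattering theory of $N$-body quantum systems*, Rev. Math. Phys. 12 (2000), 1033–1084.

[KY] T. Kato, K. Yajima, *Dirac equations with moving nuclei*, Ann. Inst. H. Poincaré Phys. Théor. 54 (1991), 209–221.

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.

[RSS] I. Rodnianski, W. Schlag, A. Soffer, *Dispersive analysis of charge transfer models*, Comm. Pure Appl. Math. 58 (2005), 149–216.

[Sk] E. Skibsted, *Finite energy subspace for time-periodic Schrödinger operators*, arXiv:2602.05719.

[SS] I. M. Sigal, A. Soffer, *The $N$-particle scattering problem: asymptotic completeness for short-range systems*, Ann. of Math. 126 (1987), 35–108.

[W] U. Wüller, *Geometric methods in scattering theory of the charge transfer model*, Duke Math. J. 62 (1991), 273–313.

[Y1] K. Yajima, *A multi-channel scattering theory for some time dependent Hamiltonians, charge transfer problem*, Comm. Math. Phys. 75 (1980), 153–178.

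[Y2] K. Yajima, *Existence and regularity of propagators for multi-particle Schrödinger equations in external fields*, Comm. Math. Phys. 347 (2016), 103–126.

[Y3] K. Yajima, *Boundedness of energy for $N$-body Schrödinger equations with time dependent small potentials*, arXiv:2403.07400.

[Yf] D. Yafaev, *Radiation conditions and scattering theory for $N$-particle Hamiltonians*, Comm. Math. Phys. 154 (1993), 523–554.

[Z1] L. Zieliński, *Complétude asymptotique pour un modèle du transfert de charge*, Ann. Inst. H. Poincaré Phys. Théor. 58 (1993), 363–411.

[Z2] L. Zieliński, *Scattering for a dispersive charge transfer model*, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997), 339–386.

[Z3] L. Zieliński, *Asymptotic completeness for multiparticle dispersive charge transfer models*, J. Funct. Anal. 150 (1997), 453–470.
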